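\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand\bC{{\mathbb C}}
\newcommand\bO{{\mathbb O}}
\newcommand\sk{{\mathsf k}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fl{{\mathfrak l}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fr{{\mathfrak r}}
\newcommand\fo{{\mathfrak o}}
\newcommand\WF{{}^{\bar{\mathsf k}}\mathsf{WF}}
\newcommand\AZ{{\mathsf{AZ}}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ind{\operatorname{ind}}
\newcommand\Spr{\operatorname{Spr}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
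\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The wavefront set: sharpness]{The Wavefront Set: Sharpness of the bounds for the Langlands parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wavefront sets in an Arthur packet of a quasi-split $p$-adic group are expected to be bounded by the Spaltenstein dual of the nilpotent orbit of the parameter. Ciubotaru--Kim and Jiang conjecture that some member of the packet attains this bound. We prove the matching lower bound for the dimension of the wavefront set, for all quasi-split groups and in every residual characteristic. It follows that the bound is attained whenever it holds. For even nilpotent orbits, our result is an unconditional theorem about Langlands quotients. For the other orbits it assumes standard properties of Arthur packets, and it rests on an unconditional theorem: the endoscopic transfer of a positive stable character preserves the codimension of the wavefront set. For large $p$, we also extend to all split groups the equality that Ciubotaru and Kim proved for hyperspecial depth-zero supercuspidal representations of classical groups.
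\end{abstract}

\maketitle

\section{\bf Introduction: the equality conjectures}

Let $\sk$ be a finite extension of $\mathbb Q_p$, with Weil group $W_\sk$ and absolute Galois group $\Gamma$. The prime $p$ is arbitrary, except in Theorem \ref{t:hyperspecial} and section \ref{s:depth-zero}. Let $G$ be a quasi-split connected reductive $\sk$-group with Lie algebra $\fg$, complex dual group $G^\vee$ and $L$-group ${}^L\!G$.

\subsection{Wavefront sets and duality}
Near the identity, a virtual character $\Theta$ of $G(\sk)$ has an expansion
\[
\Theta(\exp X)=\sum_\fo c_\fo(\Theta)\,\hat\mu_\fo(X)
\]
over the nilpotent $G(\sk)$-orbits $\fo$ in $\fg(\sk)$, see \cite{HC}. Put
\[
\delta(\Theta)=\max\{\dim\fo:\ c_\fo(\Theta)\ne0\}.
\]
If $\pi$ is irreducible, its geometric wavefront set $\WF(\pi)$ consists of the maximal elements among the orbits $G(\bar\sk)\cdot\fo$ with $c_\fo(\pi)\neq0$. So $\delta(\pi)$ is the largest dimension of an orbit in $\WF(\pi)$.

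Let $d$ and $d^\vee$ be Spaltenstein's maps from the nilpotent orbits of $\fg(\bar\sk)$ to those of $\fg^\vee$, and back. They reverse the closure order. We have $\bO\le\bO^{\rm sp}:=d^\vee d(\bO)$, with equality exactly when $\bO$ is special. If $M$ is a Levi subgroup and $\bO_M^\vee\subset\mathfrak m^\vee$ is a nilpotent orbit, then
\begin{equation}\label{e:BV}
d^\vee(G^\vee\cdot\bO_M^\vee)=\ind_M^G\,d_M^\vee(\bO_M^\vee),
\end{equation}
and likewise with $G$ and $G^\vee$ exchanged \cite[Proposition A2]{BV}.

\subsection{Arthur parameters}
Let $\bO^\vee\subset\fg^\vee$ be a $\Gamma$-stable nilpotent orbit with dominant neutral element $h^\vee$, and put $\nu=h^\vee/2$. Let $P$ be the standard parabolic subgroup whose Levi factor $L$ is dual to $Z_{G^\vee}(h^\vee)$. We view $\nu$ as a positive unramified character of $L(\sk)$. For an irreducible tempered representation $\tau$ of $L(\sk)$, write
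\[
J(\tau,\nu)=\text{the Langlands quotient of }i_P^G(\tau\otimes\nu).
\]

An Arthur parameter $\psi:W_\sk\times SL(2,\bC)\times SL(2,\bC)\to{}^L\!G$ determines such an orbit $\bO_\psi^\vee$ through its second $SL(2,\bC)$. The conjectural packet $\Pi_\psi$ of \cite{Ar1} contains the representations $J(\tau,\nu)$, where $\tau$ runs through a tempered $L$-packet of $L(\sk)$. If $\psi(w,x,y)=\varphi(w,y)$ for a tempered Langlands parameter $\varphi$, then $\Pi_\psi$ is the Aubert--Zelevinsky dual $\AZ(\Pi(\varphi))$ of the $L$-packet of $\varphi$.

\subsection{Conjectures}

\begin{conjecture}\label{conj}
Let $\psi$ be an Arthur parameter for $G$.
\begin{enumerate}
\item Every $\pi\in\Pi_\psi$ satisfies $\WF(\pi)\le d^\vee(\bO^\vee_\psi)$.
\item Some $\pi\in\Pi_\psi$ satisfies $\WF(\pi)=\{d^\vee(\bO_\psi^\vee)\}$.
\end{enumerate}
\end{conjecture}

This is the local form of Jiang's conjecture \cite[Conjecture 4.2]{Ji}. For the packets $\AZ(\Pi(\varphi))$ it is \cite[Conjecture 1.9]{CK1}. Part (1) for these packets is equivalent to the upper bound conjecture of Ciubotaru--Kim \cite{CK1} and Hazeltine--Liu--Lo--Shahidi \cite{HLLS}.

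Both parts hold for $GL(n)$ by \cite{MW}, and Ciubotaru and Kim prove both for the packets $\AZ(\Pi(\varphi))$ of $G_2$. For large $p$, the equality is known for unipotent representations with real infinitesimal character \cite{CMBO1} and for spherical Arthur representations \cite{Ok}. For split classical groups and large $p$, Atobe and Ciubotaru \cite{AC} show that $d^\vee(\bO_\psi^\vee)$ is the unique orbit of largest dimension that occurs for $\Pi_\psi$; see also Liu and Shahidi \cite{LiSh}. In types $F_4$ and $E_n$, these results reach only unipotent representations.

\subsection{Results}
This paper is about part (2), for all groups and all $p$. In section \ref{s:even} we prove the following theorem, which involves no form of the Langlands correspondence.

\begin{theorem}[Even orbits]\label{t:even}
Suppose that $\bO^\vee$ is even. For every irreducible generic tempered representation $\tau$ of $L(\sk)$,
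\[
\delta(J(\tau,\nu))\ge\dim d^\vee(\bO^\vee).
\]
\end{theorem}

To reach the other orbits we use endoscopy. Let $(H,\mathcal H,s,\xi)$ be an endoscopic datum for $G$, and let $(H_1,\xi_1)$ be a $z$-pair for it. Call a virtual character \emph{positive} if it is a nonempty linear combination of irreducible characters with positive real coefficients. The next theorem, proved in section \ref{s:transfer}, is also unconditional.

\begin{theorem}[Endoscopic transfer]\label{t:transfer}
Let $S$ be a positive stable virtual character of $H_1(\sk)$ whose endoscopic transfer is the virtual character $\Theta$ of $G(\sk)$. Then
\[
\dim G-\delta(\Theta)=\dim H-\delta(S).
\]
\end{theorem}

Given $\psi$, take $s=s_\psi:=\psi(1,1,-1)$, $H^\vee=Z_{G^\vee}(s)^\circ$ and $\mathcal H=H^\vee\psi(W_\sk)$. Choose $\xi_1$ bounded. Then $\psi_1=\xi_1\circ\psi$ is an Arthur parameter for $H_1$, and its nilpotent orbit is even. We need three of the expected properties of the packets.

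\begin{hypothesis}\label{hyp}
\begin{enumerate}
\item[(a)] $\Pi_{\psi_1}$ contains a Langlands quotient $J(\tau,\nu)$ with $\tau$ generic.
\item[(b)] There is a positive stable virtual character $S$ whose constituents are the members of $\Pi_{\psi_1}$.
\item[(c)] The transfer of $S$ is a linear combination of characters of members of $\Pi_\psi$.
\end{enumerate}
\end{hypothesis}

Property (a) follows from Shahidi's conjecture that tempered $L$-packets have generic members \cite[\S9]{Sh}. Properties (b) and (c) belong to Arthur's conjecture \cite[Conjecture 6.1]{Ar1}: the coefficients $\langle s_{\psi_1},\pi\rangle$ of his stable character are positive because $s_{\psi_1}$ is central. For classical groups, all three are part of the endoscopic classification \cite{Ar2,Mok} (up to outer automorphisms for $SO(2n)$). In section \ref{s:arthur} we deduce our main result.

\begin{theorem}\label{t:main}
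Let $G$ be any quasi-split connected reductive $\sk$-group, and let $\psi$ satisfy Hypothesis \ref{hyp}. Then some $\pi\in\Pi_\psi$ has
\[
\delta(\pi)\ge\dim d^\vee(\bO_\psi^\vee).
\]
In particular, part (1) of Conjecture \ref{conj} for $\psi$ implies part (2) for $\psi$.
\end{theorem}

There is a second equality statement in \cite{CK1}, namely Conjecture 1.6(2), which is established there for classical groups and for $G_2$. In section \ref{s:depth-zero} we prove it in all types.

\begin{theorem}[Hyperspecial supercuspidals]\label{t:hyperspecial}
Let $G$ be split and $p$ sufficiently large. Let $\pi$ be a depth-zero supercuspidal representation attached to a hyperspecial vertex. Let $\bO_\pi^\vee$ be the nilpotent part of its Langlands parameter, defined by Jordan decomposition as in section \ref{s:depth-zero}. Then $\WF(\pi)=\{d^\vee(\bO^\vee_\pi)\}$.
\end{theorem}

\begin{remark}
We do not prove part (1) of Conjecture \ref{conj}. When $\bO_\psi^\vee$ is even, Theorem \ref{t:even} names the representation $\pi$ of Theorem \ref{t:main}, and (b) and (c) are not needed. For the other orbits, we can neither identify $\pi$ nor dispense with (b) and (c).

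Several of our tools are borrowed. Lower bounds coming from Jacquet modules go back to \cite{MW}. The metaplectic obstruction to nonspecial wavefront orbits is due to M\oe glin \cite{Moe} and Jiang--Liu--Savin \cite{JLS}; see also \cite{GGS2,Ne}. It misses ten exceptional orbits, which we exclude here by comparing exponents. Matching homogeneous terms under transfer is the method of \cite[\S9]{Sh}, \cite{LiSh} and \cite{AC}, and the endoscopic group of $s_\psi$ is used in \cite{AC}. The new point in Theorem \ref{t:transfer} is that the leading term has nonzero transfer. We prove this without computing the transfer of any nilpotent orbital integral.
\end{remark}

\section{\bf Degenerate Whittaker models and exponents}

\subsection{Degenerate Whittaker models}
Fix a nontrivial character $\chi$ of $\sk$ and a nondegenerate invariant symmetric form $(\ ,\ )$ on $\fg$. In this section, subspaces of $\fg$ are identified with their $\sk$-points. Let $\pi$ be an irreducible representation of $G(\sk)$.

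Let $\lambda$ be a rational multiple of a $\sk$-cocharacter of $G$, and let $f\in\fg$ have $\lambda$-weight $-2$. The alternating form $(f,[X,Y])$ on $\fg_{\lambda\ge1}$ has radical
\[
\fn_\lambda=\fg_{\lambda>1}\oplus(\fg_{\lambda=1}\cap\fg^f),
\]
where $\fg^f$ is the centralizer of $f$. For an isotropic subalgebra $\fl\subset\fg_{\lambda\ge1}$, let $\pi_\fl$ be the space of coinvariants of $\pi$ for the character $\exp X\mapsto\chi((f,X))$ of $\exp\fl$. By the Stone--von Neumann theorem,
\begin{equation}\label{e:SvN}
\pi_{\fn_\lambda}=\omega_\lambda\otimes\mathcal W_{\lambda,f},
\end{equation}
where $\omega_\lambda$ is the Heisenberg representation attached to $\fg_{\lambda\ge1}/\fn_\lambda$. For every maximal isotropic $\fl$ we have $\pi_\fl\cong\mathcal W_{\lambda,f}$.

Say that $f$ is \emph{leading} for $\pi$ if $c_{G(\sk)\cdot f}(\pi)\ne0$ and $G(\bar\sk)\cdot f\in\WF(\pi)$.

\begin{theorem}[{\cite[I.11, I.16, I.17]{MW}, and \cite{Va} for $p=2$}]\label{t:MW}
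Let $\lambda$ be a cocharacter.
\begin{enumerate}
\item If $\mathcal W_{\lambda,f}\ne0$, then $G(\bar\sk)\cdot f\le\bO$ for some $\bO\in\WF(\pi)$.
\item If $f$ is leading, then $c_{G(\sk)\cdot f}(\pi)=\dim\mathcal W_{\lambda,f}$ for a suitable normalization of the measures. In particular, this number is positive and finite.
\end{enumerate}
\end{theorem}

\subsection{The exponent of a leading element}
Complete $f$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ over $\sk$, and regard $h$ as a cocharacter. Let $C$ be the centralizer of the triple. It acts on the symplectic space $\fg_1:=\fg_{h=1}$. For a cocharacter $z$ of $C$, put
\[
m_i=\dim(\fg^f\cap\fg_{z=i}),\qquad\rho_f(z)=\frac12\sum_{i>0}i\,m_i.
\]
Thus $m_i$ is the number of irreducible summands of $\fg_{z=i}$ under the triple. We say that a space has \emph{exponent} $c$ if each $z(x)$, $x\in\sk^\times$, acts on it by a scalar of absolute value $|x|^c$.

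Part (1) below is known \cite{Moe,JLS,GGS2}. For part (2), we follow the root exchange of \cite[\S3.2]{GGS1} and keep track of the modulus characters. Related arguments for classical groups occur in \cite{Moe}, and a similar shift appears in the highest weight theory of finite $W$-algebras \cite{BGK}.

\begin{proposition}\label{p:exponent}
Let $f$ be leading for $\pi$. Let $Z\to C$ be a $\sk$-homomorphism, where $Z$ is a Weil restriction of a split simply connected semisimple group.
\begin{enumerate}
\item The metaplectic double cover of $Sp(\fg_1)$ splits over $Z(\sk)$.
\item Let $z$ be a $\sk$-cocharacter of $Z$. The normalized Jacquet module of $\pi$ along $\exp(\fg_{z>0})$ has a nonzero quotient of exponent $-\rho_f(z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{e:SvN}, the pullback of the cover to $Z(\sk)$ acts smoothly and genuinely on $\mathcal W_{h,f}$. This space is nonzero and finite-dimensional, so the kernel of the action is open and normal. The group $Z(\sk)$ has no proper open normal subgroup. Hence the kernel maps isomorphically onto $Z(\sk)$. This proves (1), and shows that the cover acts on $\mathcal W_{h,f}$ by $\pm1$.

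For (2), we normalize the action of $z(x)$ on $\pi_\fl$, for $z$-stable $\fl$, by the factor $|\det(\Ad z(x)|\fl)|^{-1/2}$. We use the following consequence of the Schr\"odinger model. If $Y$ is a Lagrangian subspace, then the $Y$-coinvariants of the Weil representation form a line. An element $g$ stabilizing $Y$ acts on this line by a scalar of absolute value $|\det(g|Y)|^{1/2}$. Therefore, for a fixed $\lambda$ commuting with $z$, the normalized modules $\pi_\fl$ for the various $z$-stable maximal isotropic $\fl$ agree up to scalars of absolute value one.

Let $\fg(a,b)$ be the subspace of $h$-weight $a$ and $z$-weight $b$. Fix a Lagrangian subspace $\mathfrak y\subset\fg(1,0)$. For rational $t\ge0$, put $\lambda_t=h+tz$ and $\mathfrak k_t=\fg_{\lambda_t=1}\cap\fg^f$, and define
\[
\fr_t=\mathfrak y\oplus\fg_{\lambda_t>1}\oplus\bigoplus_{\substack{a+tb=1\\ b>0}}\fg(a,b),\qquad
\fl_t=\mathfrak y\oplus\fg_{\lambda_t>1}\oplus\mathfrak k_t\oplus\bigoplus_{\substack{a+tb=1\\ b<0}}\fg(a,b).
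\]
On $\fg_{\lambda_t=1}$, the alternating form pairs the $z$-weights $b$ and $-b$. Its radical $\mathfrak k_t$ has only positive $z$-weights, because $a\le0$ on $\fg^f$. So $\fr_t$ and $\fl_t$ are maximal isotropic subalgebras of $\fg_{\lambda_t\ge1}$. The function $t\mapsto\fr_t$ is a right-continuous step function with finitely many jumps. For $t>0$ and small $\epsilon>0$,
\[
\fl_t=\fr_{t-\epsilon}\oplus\mathfrak k_t.
\]

Since $Z$ is semisimple, it acts on $\fg_{h\ge2}$ with determinant one. By the first two paragraphs, $\pi_{\fr_0}$ has exponent $0$. Suppose that $\pi_{\fr_{t-\epsilon}}$ has exponent $c$. As $\pi_{\fl_t}$ is a quotient of this space, the change of normalization gives it the exponent $c-\frac12\operatorname{tr}(z|\mathfrak k_t)$. Then $\pi_{\fr_t}$ has the same exponent.

Each space $\fg^f\cap\fg(a,b)$ with $b>0$ is added exactly once, at $t=(1-a)/b>0$. Hence $\pi_{\fr_t}$ has exponent $-\rho_f(z)$ for every large integer $t$. For such $t$, the algebra $\fr_t$ is the sum of $\fg_{z>0}$ and a subalgebra of $\fg_{z=0}$. So $\pi_{\fr_t}$ is a quotient of the normalized Jacquet module. It is nonzero by Theorem \ref{t:MW}(2).
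\end{proof}

\begin{corollary}\label{c:inequality}
In Proposition \ref{p:exponent}, suppose that $\pi=J(\tau,\nu)$. Let $z^+$ be the dominant conjugate of $z$. Then $\rho_f(z)\le\langle\nu,z^+\rangle$.
\end{corollary}

\begin{proof}
After conjugation by $G(\sk)$, we may assume that $z=z^+$. Apply the geometric lemma to $i_P^G(\tau\otimes\nu)$. It gives
\[
-\rho_f(z)=\langle\nu,z'\rangle+c,
\]
where $z'$ is a Weyl conjugate of $z$, and $c$ is an exponent at $z'$ of the Jacquet module of $\tau$ along $L\cap\exp(\fg_{z'>0})$. Casselman's criterion for the tempered representation $\tau$ gives $c\ge0$. Since $-h^\vee$ is conjugate to $h^\vee$, we also have $-\langle\nu,z'\rangle\le\langle\nu,z^+\rangle$.
\end{proof}

\section{\bf Even orbits}\label{s:even}

\subsection{Nonspecial orbits}
In this subsection, $G$ is absolutely simple and simply connected. We use Bourbaki's numbering, with fundamental weights $\omega_i$ and coweights $\omega_i^\vee$. The dimensions, centralizers, weighted Dynkin diagrams and duals of nilpotent orbits are taken from \cite[\S13.1, \S13.4]{Car} and \cite[\S8.4]{CM}.

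\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$G$&$\bO$&$\dim\bO,\ \dim\bO^{\rm sp}$&$d(\bO)$&$\nu$&$z$&$m_1,m_2,\dots$&$\rho_f(z)$&$\langle\nu,z\rangle$\\
\hline\hline
$G_2$&$A_1$&$6,\ 10$&$G_2(a_1)$&$\omega_1$&$\omega_1^\vee$&$1,1,1$&$3$&$2$\\ \hline
$F_4$&$\widetilde A_2+A_1$&$36,\ 40$&$F_4(a_3)$&$\omega_3$&$\omega_2^\vee$&$3,2,1$&$5$&$4$\\ \hline
$E_6$&$2A_2+A_1$&$54,\ 58$&$D_4(a_1)$&$\omega_4$&$\omega_4^\vee$&$5,3,1$&$7$&$6$\\ \hline
$E_7$&$2A_2+A_1\ (*)$&$90,\ 94$&$E_7(a_5)$&$\omega_4+\omega_7$&$\omega_4^\vee$&$7,6,3,1$&$16$&$15$\\
$E_7$&$A_5+A_1$&$108,\ 112$&$D_4(a_1)$&$\omega_3$&$\omega_3^\vee$&$5,3,1$&$7$&$6$\\ \hline
$E_8$&$2A_2+A_1\ (*)$&$162,\ 166$&$E_8(b_5)$&$\omega_4+\omega_7+\omega_8$&$\omega_4^\vee$&$9,10,7,5,2,3$&$49$&$48$\\
$E_8$&$2A_2+2A_1\ (*)$&$168,\ 176$&$E_8(a_6)$&$\omega_4+\omega_7$&$\omega_7^\vee$&$17,9,1$&$19$&$18$\\
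$E_8$&$A_4+A_3$&$200,\ 208$&$E_8(a_7)$&$\omega_5$&$\omega_5^\vee$&$7,6,4,2,1$&$22$&$20$\\
$E_8$&$E_6(a_3)+A_1$&$204,\ 208$&$E_8(a_7)$&$\omega_5$&$\omega_7^\vee$&$9,5,1$&$11$&$10$\\
$E_8$&$E_6+A_1$&$222,\ 226$&$D_4(a_1)$&$\omega_7$&$\omega_7^\vee$&$5,3,1$&$7$&$6$\\ \hline
\end{tabular}
\medskip
\caption{The nonspecial orbits that survive the metaplectic obstruction}\label{table}
\end{table}

In Table \ref{table}, $\nu$ is half the dominant neutral element of $d(\bO)$. In the three starred rows, $f\in\bO$ is taken to be regular in the standard Levi subalgebra defined by $\nu$. In the other seven rows, $f\in\bO$ is distinguished in the maximal Levi subalgebra $\fg_{z=0}$. In all rows, $z$ centralizes a triple through $f$, and the $m_i$ are found by the Clebsch--Gordan rule.

\begin{example}
Let $V_n$ be the irreducible $\mathfrak{sl}_2$-module of dimension $n$. For $A_4+A_3$, the spaces $\fg_{z=i}$, $1\le i\le5$, are
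\[
\Lambda^2V_5\otimes V_4,\qquad V_5\otimes\Lambda^2V_4,\qquad V_5\otimes V_4,\qquad\Lambda^2V_5,\qquad V_4.
\]
For $2A_2+A_1$ in $E_{n+3}$, $n=3,4,5$, put $U=V_3\oplus V_1^{n-3}$. The spaces are
\[
V_3\otimes V_2\otimes U,\quad V_3\otimes\Lambda^2U,\quad V_2\otimes\Lambda^3U,\quad V_3\otimes\Lambda^4U,\quad V_3\otimes V_2\otimes\Lambda^5U,\quad U\otimes\Lambda^5U.
\]
In the remaining six rows they are $V_2\otimes U'$, $U'$, $V_2$. In the order of the table, $U'$ is
\begin{gather*}
V_1,\qquad V_5+V_1,\qquad V_9+V_5+V_1,\qquad V_5+2V_4+3V_3+2V_2+V_1,\\
V_9+V_7+2V_5+V_1,\qquad V_{17}+V_9+V_1.
\end{gather*}
\end{example}

\begin{lemma}\label{l:nonspecial}
Let $f$ be leading for an irreducible representation of $G(\sk)$, and suppose that $\bO=G(\bar\sk)\cdot f$ is not special. Then $\bO$ is listed in Table \ref{table}, and $C^\circ$ is semisimple and split over $\sk$.
\end{lemma}

\begin{proof}
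Normalize the Dynkin index of representations of $Sp(2r)$, $r\ge1$, so that the standard representation has index $1$.

\medskip
\noindent{\bf Step 1.} \emph{No simple factor $C_1$ of $C^\circ_{\bar\sk}$ of type $C_r$ has odd index on $\fg_1$.}

Suppose otherwise, and let $\sk'$ be the field of definition of $C_1$. The irreducible representations of $Sp(2r)$ with trivial central character are orthogonal, so they have even index. If $C_1$ were not split over $\sk'$, its Tits algebra would be a quaternion division algebra. Every other irreducible representation would then occur with even multiplicity in the $\sk'$-rational module $\fg_1\otimes\sk'$, and the index would be even. So $C_1$ is split.

We get a homomorphism $\operatorname{Res}_{\sk'/\sk}Sp(2r)\to C$. The metaplectic cover of $Sp(\fg_1)$ pulls back to the class of the metaplectic cover of $Sp(2r,\sk')$ multiplied by the index; see \cite{De}. This class is nontrivial, contrary to Proposition \ref{p:exponent}(1).

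\medskip
\noindent{\bf Step 2.} \emph{Every nonspecial orbit outside the table has such a factor.}

In type $A$ all orbits are special. In types $B$, $C$, $D$, the symplectic factors of $C$ correspond to the parts $i$ of the partition of $\bO$ that are odd (type $C$) or even (types $B$, $D$). The index of such a factor on $\fg_1$ is $\sum_j\min(i,j)$, where $j$ runs with multiplicity over the parts of the other parity. Modulo $2$, this is the number of even parts larger than $i$ in type $C$, and the number of odd parts smaller than $i$ in types $B$ and $D$. The orbit is special exactly when all these numbers are even \cite[\S6.3]{CM}.

In the exceptional types, the $C$-modules $\fg_1$ for the nonspecial orbits are tabulated in \cite[\S12]{JLS}; compare \cite{Ne}. Each of the $35$ nonspecial orbits outside Table \ref{table} has a factor of type $C_r$ with the index shown in brackets.
\begin{itemize}
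\item[$G_2$:] $\widetilde A_1$ [1].
\item[$F_4$:] $A_1$ [5], $A_2+\widetilde A_1$ [11], $B_2$ [1], $C_3(a_1)$ [3].
\item[$E_6$:] $3A_1$ [9], $A_3+A_1$ [5], $A_5$ [3].
\item[$E_7$:] $(3A_1)'$ [15], $4A_1$ [7], $(A_3+A_1)'$ [9], $A_3+2A_1$ [5], $D_4+A_1$ [3], $(A_5)'$ [5], $D_6(a_2)$ [5], $D_6$ [3].
\item[$E_8$:] $3A_1$ [27], $4A_1$ [15], $A_2+3A_1$ [21], $A_3+A_1$ [17], $A_3+2A_1$ [9], $A_3+A_2+A_1$ [15], $D_4+A_1$ [7], $2A_3$ [15], $A_5$ [9], $A_5+A_1$ [5], $D_5(a_1)+A_2$ [35], $D_6(a_2)$ [5], $E_7(a_5)$ [9], $D_5+A_1$ [5], $D_6$ [3], $A_7$ [15], $E_7(a_2)$ [5], $D_7$ [5], $E_7$ [3].
\end{itemize}

\medskip
\noindent{\bf Step 3.} \emph{For the orbits in the table, $C^\circ$ is split.}

In the unstarred rows, $C^\circ$ has type $A_1$. The triple has no fixed vector in $\fg_{z=1}$, so $z$ is the coroot of $C^\circ$. The largest $z$-weight in $\fg^f$ is $3$ or $5$, and it has multiplicity one. Thus an irreducible $C^\circ$-module of even dimension occurs exactly once in the $\sk$-rational module $\fg^f$. As in Step 1, $C^\circ$ is split.

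In the starred rows, $G$ is split, and $C$ is connected of type $2A_1$, $G_2+A_1$ and $C_2$ respectively. The centre of $C$ contains the centre of $G$. It also contains the involution $h(-1)$, which is not central in $G$ because $\bO$ is not even. Hence $C$ is simply connected, and $H^1(\sk,C)=1$ by Kneser's theorem. So $\bO(\sk)$ is a single $G(\sk)$-orbit, and we may take $f$ regular in a standard Levi subalgebra. The connected centre of the corresponding Levi subgroup is then a split maximal torus of $C$.
\end{proof}

\subsection{Proof of Theorem \ref{t:even}}
Put $\pi=J(\tau,\nu)$. The pullback of $\pi$ to the simply connected cover of the derived group is a finite sum of conjugate irreducible representations. They have the same geometric wavefront set as $\pi$. Each is of the form $J(\tau',\nu)$, with $\tau'$ tempered and generic for some Whittaker datum. The cover is a product of Weil restrictions of absolutely simple groups. Treating the factors separately, and replacing $\sk$ by finite extensions, we may assume that $G$ is absolutely simple and simply connected.

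Let $\bar P=L\bar N$ be the parabolic subgroup opposite to $P$. Since $\pi$ embeds in $i_{\bar P}^G(\tau\otimes\nu)$, its Jacquet module along $\bar N$ has the generic quotient $\tau\otimes\nu$. Let $(e_L,h_L,f_L)$ be a principal triple of $L$ that defines a Whittaker model of $\tau$. Let $\lambda$ be the sum of $h_L$ and a central cocharacter of $L$ that is very positive on $\bar N$. Then $\mathcal W_{\lambda,f_L}\ne0$. By Theorem \ref{t:MW}(1), there is $\bO\in\WF(\pi)$ with $\bO\ge G(\bar\sk)\cdot f_L$.

An even orbit is the Richardson orbit of its Jacobson--Morozov parabolic. So \eqref{e:BV} gives
\[
d(G(\bar\sk)\cdot f_L)=\ind_{L^\vee}^{G^\vee}(0)=\bO^\vee.
\]
Hence $\bO^\vee$ is special, and $d^\vee(\bO^\vee)\le\bO^{\rm sp}$.

Suppose, for a contradiction, that $\dim\bO<\dim d^\vee(\bO^\vee)$. Then $\bO$ is not special. Choose a leading element $f\in\bO(\sk)$. By Lemma \ref{l:nonspecial}, $\bO$ is in Table \ref{table} and $C^\circ$ is split.

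Over all rows of the table, only two special orbits have dimension strictly between $\dim\bO$ and $\dim\bO^{\rm sp}$. They are $E_6(a_3)$ in $E_7$ and $E_8(a_6)$ in $E_8$. In both cases the dual orbit is $D_4(a_1)+A_1$, which is not even. Therefore $d^\vee(\bO^\vee)=\bO^{\rm sp}$. It follows that $\bO^\vee=d(\bO)$, and that $\nu$ is the weight in the table.

As $C^\circ$ is split, a positive multiple of the cocharacter $z$ in the table is conjugate to a $\sk$-cocharacter of the simply connected cover of $C^\circ$. Corollary \ref{c:inequality} now gives $\rho_f(z)\le\langle\nu,z\rangle$. This is false in every row.\qed

\section{\bf Endoscopic transfer}\label{s:transfer}

We keep the notation of Theorem \ref{t:transfer}, and regard $\fh$ as a direct factor of the Lie algebra of $H_1$. Let $D_G$ and $D_H$ be the Weyl discriminants.

\subsection{Transfer factors for Lie algebras}
Let $X\in\fg(\sk)$ be regular semisimple with centralizer $T$. Write $Y\mapsto X$ if the stable class of $Y\in\fh(\sk)$ corresponds to that of $X$. In that case there is a unique admissible isomorphism from the centralizer $T_Y$ onto $T$ that takes $Y$ to $X$. It is defined over $\sk$, and it transports $s$ to an element
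\[
s_Y\in(T^\vee/Z(G^\vee))^\Gamma.
\]
It identifies the coroots of $(H,T_Y)$ with the coroots of $(G,T)$ that are trivial on $s_Y$. By Tate--Nakayama duality, the connected component of $s_Y$ is a character $\kappa_Y$ of $H^1(\sk,T_{\rm sc})$.

The group $H^1(\sk,T_{\rm sc})$ maps onto the set of $G(\sk)$-classes in the stable class of $X$. We write this map as $a\mapsto X_a$, with base point $X_1$ in a fixed Kostant section. Kottwitz's theorem \cite[\S5]{Ko} says that the normalized transfer factor for Lie algebras, without the discriminant term, is
\begin{equation}\label{e:Kottwitz}
\Delta(Y,X_a)=\kappa_Y(a)^{\pm1}.
\end{equation}
The sign depends only on conventions.

\subsection{A test function}
Let $R$ be a quasi-split connected reductive group with a $\sk$-pinning, and let $E/\sk$ be a finite Galois extension that splits it. The pinning defines a Chevalley model over the integers $\mathcal O_E$. Put
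\[
K_R=R(\sk)\cap R(\mathcal O_E),\qquad\Lambda_R=\operatorname{Lie}(R)(\sk)\cap\operatorname{Lie}(R)(\mathcal O_E).
\]
These do not depend on $E$, and the lattice $\Lambda_R$ is stable under $K_R$. The group $K_R$ is the stabilizer of the special point given by the Chevalley--Steinberg valuation \cite[\S4.2]{BT}, so it satisfies the Iwasawa decomposition. Normalize the Haar measure by $\vol(K_R)=1$. This convention includes tori, and it is respected by all $\sk$-isomorphisms of tori.

Fix a $\sk$-pinning of $H$. For regular semisimple $Y\in\fh(\sk)$, put
\[
I_H(Y)=|D_H(Y)|^{1/2}\sum_{Y'}\int_{H(\sk)/T_{Y'}(\sk)}1_{\Lambda_H}(\Ad(g)Y')\,dg,
\]
where $Y'$ runs over the $H(\sk)$-classes in the stable class of $Y$. For unramified data and large $p$, the next lemma would follow from the fundamental lemma. The direct proof needs neither restriction.

\begin{lemma}\label{l:symmetry}
If $Y\mapsto X$, $Y'\mapsto X$ and $\kappa_Y=\kappa_{Y'}$, then $I_H(Y)=I_H(Y')$.
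\end{lemma}

\begin{proof}
Let $M$ and $M'$ be the centralizers in $H$ of the maximal split subtori of $T_Y$ and $T_{Y'}$. After conjugation by $H(\sk)$, they are standard Levi subgroups, and they inherit pinnings from $H$.

Transported to $T$, the coroots of $(M,T_Y)$ are the coroots $\alpha^\vee$ of $G$ whose Galois average is zero and which satisfy $\alpha^\vee(s_Y)=1$. The same holds for $Y'$. By assumption, $s_Ys_{Y'}^{-1}$ lies in the identity component of $(T^\vee/Z(G^\vee))^\Gamma$. A coroot with zero Galois average is trivial on this identity component. So the $\sk$-isomorphism $T_Y\to T\to T_{Y'}$ matches the root data of $M$ and $M'$, and it extends to an inner twisting $M\to M'$.

Compose this twisting with an inner automorphism over $\bar\sk$ so that it matches the pinnings. The result is defined over $\sk$, and it takes $Y$ to a stable conjugate of $Y'$. Therefore
\begin{equation}\label{e:Levi}
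I_M(Y)=I_{M'}(Y').
\end{equation}

Let $MN$ be the standard parabolic subgroup of $H$ with Levi factor $M$. The $M(\sk)$-classes in the $M$-stable class of $Y$ correspond bijectively to the $H(\sk)$-classes in its $H$-stable class. We have
\[
K_H\cap MN=K_M(K_H\cap N),\qquad\Lambda_H\cap(\mathfrak m+\fn)=\Lambda_M\oplus(\Lambda_H\cap\fn).
\]
The Iwasawa decomposition and the change of variables $n\mapsto\Ad(n)Y-Y$ now give
\[
I_H(Y)=\frac{\vol(\Lambda_H\cap\fn)}{\vol(K_H\cap N)}\,I_M(Y),
\]
where the measures on $\fn(\sk)$ and $N(\sk)$ correspond under the exponential map.

For a pinned group $R$, let $b(R)$ be the same ratio of volumes for the unipotent radical of its standard Borel subgroup. The ratio in the last formula equals $b(H)/b(M)$. Since $M$ and $M'$ are isomorphic as pinned groups, $b(M)=b(M')$. The lemma follows from \eqref{e:Levi}.
\end{proof}

\subsection{Proof of Theorem \ref{t:transfer}}
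Put $S_n=\sum_{\dim\fo=n}c_\fo(S)\hat\mu_\fo$, and define $\Theta_n$ in the same way. These are locally integrable functions, and $S_n(t^2Y)=|t|^{-n}S_n(Y)$ for $t\in\sk^\times$ \cite{HC}. Since $S$ is stable, this homogeneity shows that every $S_n$ is constant on regular semisimple stable classes.

The transfer identity is
\[
|D_G(g)|^{1/2}\Theta(g)=\sum_\gamma\Delta(\gamma_1,g)\,|D_H(\gamma)|^{1/2}S(\gamma_1),
\]
for strongly regular $g$. Here $\gamma$ runs over the stable classes in $H(\sk)$ that correspond to $g$, and $\gamma_1\in H_1(\sk)$ lifts $\gamma$. Fix a regular semisimple $X$, and take $g=\exp(t^2X)$ with $t$ small. Then we may take $\gamma_1=\exp(t^2Y)$ with $Y\mapsto X$. The transfer factor equals $c\,\Delta(Y,X)$, where $c\ne0$ is independent of $X$, $Y$ and $t$; see \cite[\S2.3]{Wa} and \cite{Ko}. Comparing the powers of $|t|$, we obtain
\begin{equation}\label{e:homogeneous}
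|D_G(X)|^{1/2}\,\Theta_{n+\dim G-\dim H}(X)=c\sum_{Y\mapsto X}\Delta(Y,X)\,|D_H(Y)|^{1/2}S_n(Y)
\end{equation}
for all $n$. The functions $\hat\mu_\fo$ are linearly independent. So $\delta(\Theta)\le\delta(S)+\dim G-\dim H$. It remains to show that the right side of \eqref{e:homogeneous} is not identically zero for $n=\delta(S)$.

By Theorem \ref{t:MW}(2) and the positivity of $S$, there is no cancellation among the orbits of largest dimension that occur for the constituents of $S$. Thus
\begin{equation}\label{e:max}
\delta(S)=\max\{\delta(\sigma):\ \sigma\text{ a constituent of }S\}.
\end{equation}
Moreover, the numbers $c_\fo(S)$ with $\dim\fo=n=\delta(S)$ are nonnegative and not all zero. Every nilpotent orbit meets the dual lattice $\Lambda_H^\perp$ in a nonempty open subset. Hence
\begin{equation}\label{e:positive}
\int_{\Lambda_H}S_n(Y)\,dY=\vol(\Lambda_H)\sum_{\dim\fo=n}c_\fo(S)\,\mu_\fo(\Lambda_H^\perp)>0.
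\end{equation}

Put $F=|D_H|^{1/2}S_n$, and suppose that $\sum_{Y\mapsto X}\Delta(Y,X)F(Y)=0$ for all $X$. Apply this to all the elements $X_a$. By \eqref{e:Kottwitz} and the linear independence of characters,
\[
\sum_{Y\mapsto X,\ \kappa_Y=\kappa}F(Y)=0\qquad\text{for every }X\text{ and every }\kappa.
\]
Lemma \ref{l:symmetry} then gives
\begin{equation}\label{e:fibre}
\sum_{Y\mapsto X}F(Y)\,I_H(Y)=0\qquad\text{for every }X.
\end{equation}

Give the sets of regular semisimple stable classes in $\fh(\sk)$ and $\fg(\sk)$ the measures that are locally those of the Cartan subalgebras. The latter are transported from the tori by the exponential map. As $G$ is quasi-split, the map $Y\mapsto X$ is defined on all $G$-regular classes. It has finite fibres, and it locally preserves these measures. By the Weyl integration formula, the integral in \eqref{e:positive} is a positive multiple of the absolutely convergent integral
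\[
\int F(Y)I_H(Y)\,dY=\int\Big(\sum_{Y\mapsto X}F(Y)I_H(Y)\Big)\,dX.
\]
This vanishes by \eqref{e:fibre}, contradicting \eqref{e:positive}.\qed

\section{\bf Arthur packets}\label{s:arthur}

Let $H$ be the endoscopic group attached to $s_\psi$. The Lie algebra $\fh^\vee$ is the sum of the even eigenspaces of $\operatorname{ad}h^\vee$ in $\fg^\vee$. It contains the $\mathfrak{sl}_2$-triple of $\psi$, and the resulting nilpotent orbit $\bO_H^\vee\subset\fh^\vee$ is even. The following identity is a consequence of the work of Barbasch--Vogan and Joseph.

\begin{lemma}\label{l:dimension}
We have $\dim G-\dim d^\vee(\bO_\psi^\vee)=\dim H-\dim d_H^\vee(\bO_H^\vee)$.
\end{lemma}

\begin{proof}
By \cite[Corollary A3]{BV}, the closure of $d^\vee(\bO_\psi^\vee)$ is the associated variety of the maximal ideal of $U(\fg_\bC)$ with infinitesimal character $\nu$. The same statement holds for $H$.

The codimension of this variety in the nilpotent cone is twice the degree of the Goldie rank polynomial of the ideal. That degree depends only on the integral Weyl group of $\nu$ and on the stabilizer of $\nu$ in it; see \cite{Jo} and \cite[\S3]{BV}. The coroots of $G$ that are integral on $\nu$ are exactly the coroots of $H$. So the codimensions for $G$ and $H$ agree. The two groups have the same rank, and the lemma follows.
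\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $S$ be as in Hypothesis \ref{hyp}(b), and let $\Theta$ be its transfer. By Hypothesis \ref{hyp}(a), Theorem \ref{t:even} for $H_1$, and \eqref{e:max},
\[
\delta(S)\ge\dim d_H^\vee(\bO_H^\vee).
\]
Theorem \ref{t:transfer} and Lemma \ref{l:dimension} give
\[
\delta(\Theta)=\delta(S)+\dim G-\dim H\ge\dim d^\vee(\bO_\psi^\vee).
\]
By Hypothesis \ref{hyp}(c), some $\pi\in\Pi_\psi$ has $\delta(\pi)\ge\delta(\Theta)$. This proves the first assertion.

Suppose in addition that $\WF(\pi)\le d^\vee(\bO_\psi^\vee)$. An orbit of dimension $\delta(\pi)$ in $\WF(\pi)$ must then equal $d^\vee(\bO_\psi^\vee)$, so it is the only element of $\WF(\pi)$.
\end{proof}

\begin{example}
Let $G=E_8$, and let $\bO_\psi^\vee$ be the minimal orbit. Then $L$ has type $E_7$, and the Jacquet module detects only the orbit $E_7$, of dimension $232$. The group $H$ has type $E_7\times A_1$, and $d_H^\vee(\bO_H^\vee)$ is the regular orbit of the first factor, of dimension $126$. Transfer gives the lower bound $126+(248-136)=238$. This is the dimension of the subregular orbit $d^\vee(\bO_\psi^\vee)$.
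\end{example}

\section{\bf Depth-zero supercuspidal representations}\label{s:depth-zero}

Let $G$ be split, let $\mathbb F_q$ be the residue field of $\sk$, and let $p$ be large enough for \cite{CMBO2} and \cite{Lu1} to apply. Let $\pi$ be a depth-zero supercuspidal representation attached to a hyperspecial vertex and to a cuspidal representation $\sigma$ of $G(\mathbb F_q)$.

\subsection{The nilpotent parameter}
The Lusztig series of $\sigma$ is labelled by a semisimple element $\theta$, which we view as an element of finite order in $G^\vee$. In this section, $H^\vee=Z_{G^\vee}(\theta)^\circ$. Jordan decomposition attaches to $\sigma$ a cuspidal unipotent representation of an $\mathbb F_q$-form of the dual group $H$. This gives a unipotent supercuspidal representation of the corresponding unramified group, and Lusztig's classification \cite{Lu2} assigns to it a nilpotent orbit $\bO_H^\vee\subset\fh^\vee$. Following the construction of parameters by Jordan decomposition (see \cite{Fu}), we define
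\[
\bO_\pi^\vee=G^\vee\cdot\bO_H^\vee.
\]
For classical groups and for $G_2$, this is the orbit used in \cite[\S4.1, \S5.2]{CK1}.

On each simple factor of $\fh^\vee$, the orbit $\bO_H^\vee$ is the special orbit of the family that contains the cuspidal unipotent representations. The possible classical factors and their partitions are
\begin{align*}
\mathfrak{sl}(m(m+1)/2):&\quad(m,m-1,\dots,1),&
\mathfrak{sp}(2m^2+2m):&\quad(2m,2m,\dots,4,4,2,2),\\
\mathfrak{so}(2m^2):&\quad(2m-1,2m-1,\dots,1,1),&
\mathfrak{so}(2m^2+2m+1):&\quad(2m+1,2m-1,2m-1,\dots,1,1).
\end{align*}

By \cite[Theorem 3.0.4]{CMBO2}, $\WF(\pi)$ consists of the Kawanaka wavefront set $\bO_\sigma$ of $\sigma$. Let $\Spr$ denote the Springer representation for the trivial local system, and let $W_H\subset W$ be the Weyl groups of $H$ and $G$. Lusztig's formula \cite[Theorem 11.2]{Lu1}, in the form of \cite[Lemma 2.8(3), Theorem 3.4]{CK2}, is
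\begin{equation}\label{e:Lusztig}
\Spr(\bO_\sigma)=j_{W_H}^W\Spr(d_H^\vee(\bO_H^\vee)).
\end{equation}

\subsection{Equality}
For general representations of $G(\mathbb F_q)$, the Kawanaka wavefront set can be strictly smaller than the dual of the nilpotent parameter. A criterion for equality is given in \cite[Theorem B]{CK2}. For cuspidal representations, equality is forced by the following property.

\begin{lemma}\label{l:Levi}
There is a Levi subgroup $M^\vee$ of $G^\vee$ that is contained in $H^\vee$ and whose Lie algebra meets $\bO_H^\vee$.
\end{lemma}

\begin{proof}
Replace $G^\vee$ by the Levi subgroup that centralizes $Z(H^\vee)^\circ$, and pass to the simple factors of its adjoint group. We may then assume that $G^\vee$ is simple and adjoint, and that $H^\vee$ is semisimple. If $H^\vee=G^\vee$, as always happens in type $A$, take $M^\vee=G^\vee$.

Otherwise, fix $N\in\bO_H^\vee$. It is enough to find a torus that contains $\theta$ and centralizes $N$, because its centralizer in $G^\vee$ is then a suitable $M^\vee$.

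In types $B$, $C$ and $D$, the element $\theta$ is the image of an involution of the defining space. Up to isogeny, $H^\vee$ is the product of the classical groups of the two eigenspaces. At least one of these groups is symplectic or even orthogonal. On that eigenspace, all parts of $N$ have even multiplicity. So the corresponding component of $N$ lies in the Lie algebra of a Siegel Levi subgroup. The centre of this subgroup is a torus containing $-1$, and its image in $G^\vee$ is the required torus.

In the exceptional types, $H^\vee$ is obtained by deleting one node from the extended Dynkin diagram. Its classical factors must appear in the list above, so they have type $A_2$, $A_5$, $B_2$ or $D_4$. The only possibilities are
\[
A_2\subset G_2,\qquad A_2+\widetilde A_2\subset F_4,\qquad3A_2\subset E_6,\qquad A_2+A_5\subset E_7,\qquad A_2+E_6\subset E_8.
\]
In each case, $Z(H^\vee)$ has order $3$ and is the centre of a factor $SL(3)$. The component of $N$ in this factor has partition $(2,1)$. After conjugation, it is centralized by the torus $\{\operatorname{diag}(x,x,x^{-2})\}$, which contains the centre of $SL(3)$.
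\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyperspecial}]
The group $M^\vee$ of Lemma \ref{l:Levi} is a Levi subgroup of both $G^\vee$ and $H^\vee$. Let $\bO_M^\vee$ be an $M^\vee$-orbit in $\mathfrak m^\vee\cap\bO_H^\vee$, and put $E=\Spr(d_M^\vee(\bO_M^\vee))$. Induction of orbits corresponds to $j$-induction of Springer representations \cite{LuSp}. So \eqref{e:BV} gives
\[
\Spr(d_H^\vee(\bO_H^\vee))=j_{W_M}^{W_H}E,\qquad\Spr(d^\vee(\bO_\pi^\vee))=j_{W_M}^WE.
\]
By \eqref{e:Lusztig} and the transitivity of $j$-induction, $\bO_\sigma=d^\vee(\bO_\pi^\vee)$.
\end{proof}

\end{document}
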